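% Claude. Autonomous unpublished manuscript
\magnification=1200
\baselineskip=14pt
\font\tenbb=msbm10
\newfam\bbfam \textfont\bbfam=\tenbb
\def\Cb{{\fam\bbfam C}} \def\Pb{{\fam\bbfam P}}
\def\Qb{{\fam\bbfam Q}} \def\Zb{{\fam\bbfam Z}}
\def\Oc{{\cal O}} \def\s{\sigma} \def\ve{\varepsilon}
\def\G{\Gamma} \def\Lb{\Lambda} \def\ot{\otimes} \def\ra{\rightarrow}
\def\mult{{\rm mult}} \def\Pic{{\rm Pic}}

\centerline{\bf Seshadri constants of Prym varieties}

\vglue 1cm

Let $C$ be a smooth complex projective curve of genus $g$, let $X \ra C$ be a connected \'etale double cover with involution $\s$, and let $(P,\Xi)$ be its Prym variety, a principally polarized abelian variety of dimension $g-1$. The Seshadri constant $\ve(P)$ is the infimum of $\Xi \cdot Z / \mult_0 Z$ over the curves $Z \subset P$ through the origin. Bauer [Ba] proved that $\ve(P) \leq \sqrt{2g-4}$, after Lazarsfeld [L1] had obtained the bound $\sqrt g$ for Jacobians. In the other direction, Lazarsfeld deduced from the work of Buser and Sarnak [BS] a lower bound of order $\log g$ for a very general Jacobian, and asked for the true rate of growth. Jacobians being limits of Prym varieties [Be], this logarithmic bound holds for a very general Prym variety too. I know of no better one in the literature.

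\smallskip

Here we settle the question for Prym varieties, up to a bounded error: when $g$ is large and the cover is very general,
$$
\sqrt{2g} - 21 \leq \ve(P) \leq \sqrt{2g-4}
$$
(Th.~1). We also show that the analogous constant for subvarieties of dimension $k$ has order $\sqrt{gk}$, uniformly in $k$ (Th.~2). Whether Bauer's inequality is an exact equality is not decided.

\smallskip

For the lower bounds it is enough to find one good cover. When $X$ maps to a suitable abelian surface, Bogomolov's inequality forces a curve of $P$ with large multiplicity at the origin to be parametrized by divisors $D - \s D$, where $D$ has few distinct points. This step uses the analysis of torsion sheaves by Arcara and Bertram [AB], an elementary variant of the positivity lemma of Bayer and Macr\`\i\ [BM], and Reider's extension argument [Re]. It gives the right order of magnitude. To reach the constant $\sqrt 2$ we let the surface degenerate to a torus, so that the normalization of the limit of $X$ carries two odd functions of degree close to $\sqrt{2g}$. For the symmetric square of a curve, the use of such a pencil is due to Kouvidakis [K], and the use of nodal limits to Ciliberto and Kouvidakis [CK] (see also [Ro]).

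\smallskip

Section~1 contains the inequalities coming from the abelian surface (Prop.~1 and 2). Section~2 constructs the limit curve (Prop.~3) and studies its smoothings (Prop.~4 and 5). In Section~3 we estimate the degree of curves in the resulting Prym variety (Prop.~6) and derive both theorems. The upper bound in Th.~2 comes from the degree of the secant varieties of $C$.

\vglue 1cm

\noindent {\bf 1. Curves on abelian surfaces}

\smallskip

\noindent {\bf 1.1.} Let $X$ be a smooth projective curve of genus $h$ and $(J,\Theta)$ its Jacobian. The letter $\G$ always denotes a smooth connected projective curve. If $\gamma : \G \ra J$ is not constant, $m(\gamma)$ is the length of the scheme $\gamma^{-1}(0)$. When $\gamma$ is the normalization of its image, this is the multiplicity of the image at $0$. The ratio $\deg \gamma^* \Theta / m(\gamma)$ does not change when $\G$ is replaced by a finite cover.

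\smallskip

Throughout this section we make the following hypothesis.

\smallskip

\item{(H)} {\it There are an abelian surface $S$ of Picard number one and a morphism $\iota : X \ra S$, birational onto a curve $H$ with $H^2 = 2N$, such that $N$ divides $D \cdot H$ for every divisor $D$ on $S$, and $\nu := N+1-h \leq N/200$.}

\smallskip

\noindent By adjunction, $\nu$ is the length of $\iota_* \Oc_X / \Oc_H$.

\medskip

\noindent {\bf Proposition 1.} {\it

\noindent {\rm i)} Let $D,D'$ be effective divisors on $X$ of the same degree, less than $N/8$, and let $\alpha \in \Pic^0(S)$. If $\Oc_X(D-D') \simeq \iota^* \alpha$, then $\alpha$ is trivial and $D = D'$.

\noindent {\rm ii)} Assume $\deg \gamma^* \Theta < N m(\gamma)/200$. Then, for all but finitely many $s \in \G$, we have $\gamma(s) = \iota^* \alpha \ot \Oc_X(D-D')$ with $\alpha \in \Pic^0(S)$ and $D,D'$ effective of degree at most $N/100$.}

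\bigskip

\noindent {\bf 1.2.} Given a bounded complex $E$ of coherent sheaves on $S$, let $r(E)$ be its rank, $\chi(E)$ its Euler characteristic, and $c(E) = c_1(E) \cdot H / 2N \in {1 \over 2} \Zb$. The slope of a torsion free sheaf is $c/r$. Bogomolov's inequality says that a slope semi-stable sheaf satisfies
$$
r \, \chi \leq N c^2 \, . \leqno (1)
$$

Let ${\cal T}$ be the class of sheaves all of whose non-zero torsion free quotients have slope $> -1/2$. Let ${\cal F}$ be the class of torsion free sheaves all of whose non-zero subsheaves have slope $\leq -1/2$. The complexes with ${\cal H}^{-1} \in {\cal F}$, ${\cal H}^0 \in {\cal T}$ and no other cohomology form an abelian subcategory ${\cal A}$ of the derived category ([AB], \S~2). By the long exact sequence of cohomology sheaves, a subobject in ${\cal A}$ of a sheaf $E \in {\cal T}$ is the same as a map of sheaves $K \ra E$ with $K \in {\cal T}$ and kernel in ${\cal F}$. The additive function $\ell = c + r/2 \in {1 \over 2} \Zb$ is non-negative on ${\cal A}$.

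\smallskip

Fix a real number $t$ with $0 < t \leq N/8$ and put
$$
z(E) = \chi(E) + (h-1) \, c(E) + t \, r(E) \, .
$$
If $V$ is a vector bundle on $X$, $Z \subset S$ a subscheme of finite length $|Z|$, and $\alpha \in \Pic^0(S)$, then
$$
z(\iota_* V) = \deg V \, , \qquad z(I_Z \ot \alpha) = t - |Z| \, .
$$
When $E \in {\cal A}$ and $\ell(E) = 0$, the sheaf ${\cal H}^0(E)$ has finite length and ${\cal H}^{-1}(E)$ is zero or semi-stable of slope $-1/2$. By (1), the latter has $z \leq r(t + \nu/2 - N/4) \leq 0$. Hence
$$
E \in {\cal A}, \ \ell(E) = 0 \ \Longrightarrow \ z(E) \geq 0 \, . \leqno (2)
$$
The next statement is adapted from [AB], \S~3.

\medskip

\noindent {\bf Lemma 1.} {\it Let $L \in J$. Any subobject $K$ of $\iota_* L$ in ${\cal A}$ with $z(K) > 0$ is of the form $I_Z \ot \alpha$, with $\alpha \in \Pic^0(S)$ and $|Z| < t$.}

\medskip

\noindent {\bf Proof of Lemma 1.} We have $\ell(\iota_* L) = 1$ and $z(\iota_* L) = 0$. Applying (2) to the quotient, we get $\ell(K) \leq 1/2$. The torsion of $K$ injects into $\iota_* L$, whose non-zero subsheaves have $\ell = 1$. So $K$ is torsion free. Each of its Harder--Narasimhan factors has $\ell \geq 1/2$, hence $K$ is semi-stable and $\ell(K) = 1/2$. If $r$ is its rank, (1) gives
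$$
z(K) \leq {N \over 4r} - r \left( {N \over 4} - {\nu \over 2} - t \right) - {\nu \over 2} \leq {N \over 4r} - {rN \over 16} \, .
$$
Therefore $r = 1$ and $c(K) = 0$. \hfill q.e.d.

\bigskip

\noindent {\bf 1.3. Proof of Proposition 1.} For i), take $t = N/8$. Let $I$ be the kernel of $\Oc_S \ra \iota_* \Oc_{D'}$ and $K_1 = I \ot \alpha^{-1}$, so that $z(K_1) > 0$. The given isomorphism defines a non-zero map
$$
K_1 \ra \iota_* \Oc_X(-D) \subset \iota_* \Oc_X \, .
$$
Its kernel has rank one and slope $-1$, as does the kernel of $\Oc_S \ra \iota_* \Oc_X$. Thus $K_1$ and $\Oc_S$ are subobjects of $\iota_* \Oc_X$ in ${\cal A}$. Let $K$ be their sum and $K_0$ their intersection. If $K_0 \ne 0$, it is a torsion free sheaf in ${\cal T}$, so $\ell(\Oc_S / K_0) = 0$. In all cases (2) gives $z(K_0) \leq z(\Oc_S)$, whence $z(K) \geq z(K_1) > 0$.

By Lemma~1, and because $K$ has a non-zero section, $K = \Oc_S$. So the map $K_1 \ra \iota_* \Oc_X$ factors through $\Oc_S$. This means that $\alpha$ is trivial and that the rational function with divisor $D-D'$ is constant.

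\smallskip

For ii), take $t = N/200$ and $m = m(\gamma)$. Call an object of ${\cal A}$ {\it good} if $z \leq 0$ on all its subobjects. A direct sum of good objects is good. Suppose that $\iota_* \gamma(s)$ is good for infinitely many $s$.

Let ${\cal L}$ be the line bundle on $X \times \G$ defining $\gamma$, normalized to have degree zero on both rulings. Then ${\cal L}^2 = -2 \deg \gamma^* \Theta$. Choose a line bundle $M$ of large degree on $\G$ and let $V$ be the direct image of ${\cal L} \ot M$ on $X$. By Grothendieck--Riemann--Roch, $\deg V = - \deg \gamma^* \Theta$. Restriction to the scheme $\gamma^{-1}(0)$ gives an exact sequence
$$
0 \ra V' \ra V \ra \Oc_X^{\oplus m} \ra 0 \, .
$$
Restriction to enough of the good points $s_i$ embeds $V$ in $\bigoplus \gamma(s_i)$.

Let $K$ be the fiber product of $\iota_* V$ and $\Oc_S^{\oplus m}$ over $\iota_* \Oc_X^{\oplus m}$. It is an extension of $\Oc_S^{\oplus m}$ by $\iota_* V'$, so it lies in ${\cal T}$. The map $K \ra \bigoplus \iota_* \gamma(s_i)$ has kernel $\Oc_S(-H)^{\oplus m} \in {\cal F}$. Therefore
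$$
tm - \deg \gamma^* \Theta = z(K) \leq 0 \, ,
$$
contrary to our assumption.

Consequently, for almost all $s$, Lemma~1 provides a non-zero map $I_Z \ot \alpha \ra \iota_* \gamma(s)$ with $|Z| < t$. Write $I_Z \, \Oc_X = \Oc_X(-D')$. Then $\deg D' \leq |Z| + \nu \leq N/100$, and we obtain a non-zero map $\iota^* \alpha \, (-D') \ra \gamma(s)$. Its divisor is $D$. \hfill q.e.d.

\bigskip

\noindent {\bf 1.4.} Let $W$ be a divisor on $X \times \G$ which is the sum of the graphs of $j$ maps $\G \ra X$, not necessarily distinct. Denote by $e(W)$ the sum of the degrees of these maps, and set
$$
\delta(W) = W^2/2 + (h-1) \, e(W) \, .
$$
By adjunction $\chi(\Oc_W) = j \, \chi(\Oc_{\G}) - \delta(W)$. When the graphs are distinct, $\delta(W)$ is the sum of their pairwise intersection numbers.

\medskip

\noindent {\bf Proposition 2.} {\it If $j < N/2$, then $\delta(W) \leq 4 \sqrt{jN} \, e(W)$.}

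\medskip

\noindent {\bf 1.5. Proof of Proposition 2.} Choose a rational number $u = k/n^2$ with $\sqrt{2j/N} < u \leq 1$. Let $E$ be the direct image of $\Oc_S(kH)$ under multiplication by $n$, and $\rho$ its rank. The pull-back of $E$ by this isogeny is a sum of translates of $\Oc_S(kH)$. So $E$ is semi-stable of slope $u$, and $\chi(E) = \rho N u^2$.

\smallskip

We claim that $H^1(S, I_Z \ot E) = 0$ when $|Z| = j$. By Serre duality, we must show that every extension
$$
0 \ra E^* \ra G \ra I_Z \ra 0
$$
splits. Let $r_i$ and $-\mu_i$ be the ranks and slopes of the Harder--Narasimhan factors of $G$, with $0 \leq \mu_1 < \mu_2 < \cdots \leq u$. Computing $c(G)$, and bounding $\chi(G) = \rho N u^2 - j$ by (1), we find
$$
\sum r_i (u - \mu_i) = u \, , \qquad N \sum r_i \, \mu_i (u - \mu_i) \leq j \, .
$$
Hence $\mu_1 \leq j/(Nu) < u/2$, and the first relation forces $r_1 = 1$. Now $\mu_1$ lies in ${1 \over 2} \Zb$, so it vanishes. The first factor of $G$ thus maps isomorphically onto a subsheaf $I' \subset I_Z$ of finite colength. The extension splits over $I'$. Since ${\rm Ext}^1(I_Z / I', E^*) = 0$, it splits.

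\smallskip

Assume first that none of our maps is constant. The general fiber of $W \ra \G$ then embeds in $S$. By the claim, the direct image on $\G$ of $E_{\mid W}$ is generically generated by its sections. Its degree, $\rho \, (2Nu \, e(W) - \delta(W))$, is therefore non-negative. Letting $u$ decrease, we get $\delta(W) \leq 2 \sqrt{2jN} \, e(W)$.

Each constant map adds $e(W)$ to $\delta(W)$, and $2\sqrt{2jN} + j \leq 4 \sqrt{jN}$. \hfill q.e.d.

\vglue 1cm

\noindent {\bf 2. A degenerate double cover}

\smallskip

\noindent {\bf 2.1.} From now on $g$ is large. Let $a$ be the smallest positive integer with $b := 2a^2 + 2 - g \geq 0$, and put $N = 4a(a+1)$. Then
$$
b < 4a \, , \qquad 2a < \sqrt{2g} + 2 \, , \qquad 2g \leq N < 2g + 12a \, . \leqno (3)
$$
Let $\s$ act on $\Pb^1 \times \Pb^1$ by $\s(x,y) = (-x,-y)$. Given $\lambda \in \Cb^*$, consider the $\s$-invariant polynomials $F(x,y)$, of degree $2a+2$ in $x$ and $2a$ in $y$, such that
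$$
F(0,y) = (1+y^2)^a \, , \qquad F(x,0) = (1+x^2)^{a+1} \, ,
$$
and such that the coefficients of $x^{2a+2}$ and of $y^{2a}$ are, respectively,
$$
(1 + \lambda^{a+1} y^2)^a \qquad \hbox{and} \qquad (1 + \lambda^a x^2)^{a+1} \, .
$$
These conditions agree at the four corners. The curve $F = 0$ avoids the fixed points of $\s$, and it meets the complement of $(\Cb^*)^2$ in a set $\partial$ of eight points.

Choose a $\s$-stable set $R$ of $2b$ points of $(\Cb^*)^2$, contained in a grid with $O(\sqrt a)$ rows and columns. Let $U_{\lambda}$ be the affine space of those $F$ which vanish doubly on $R$.

\medskip

\noindent {\bf Proposition 3.} {\it The space $U_{\lambda}$ is not empty. Its general member defines an irreducible curve whose only singularities are nodes at $R$, and whose normalization $X'$ has the following property. Given a non-empty $\s$-stable set of at most $1152$ non-constant maps $\G \ra X'$, there are a member $q_0$ and a function $f \in \{ x,y \}$ such that $f \circ q_0 \ne f \circ q$ for every other member $q$.}

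\medskip

\noindent {\bf 2.2. Proof of Proposition 3.} We are free to add $xy \, \Phi$ to $F$, where $\Phi$ is invariant of bidegree $(2a,2a-2)$. Polynomials of degree $O(\sqrt a)$ interpolate arbitrary $2$-jets on $R$, together with arbitrary values at a bounded number of other points. By averaging, invariant data are interpolated by invariant polynomials.

So $U_{\lambda}$ is not empty, and its general member has nodes at $R$ and is smooth at $\partial$. The linear system spanned by $U_{\lambda}$ has no other base point, and it separates general orbits of $\s$. Bertini's theorems give irreducibility and smoothness elsewhere.

\smallskip

Suppose that the last property fails for a set of $2k$ maps. Then the curve contains infinitely many $\s$-stable sets of $2k$ points of $(\Cb^*)^2 - R$ on which each of $x$ and $y$ takes at most $k$ values. These values come in opposite pairs, so such sets depend on at most $k$ parameters. Each of them imposes $k$ independent conditions on $U_{\lambda}$. Hence the general curve contains only finitely many. \hfill q.e.d.

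\bigskip

\noindent {\bf 2.3.} Fix a general pair $(\lambda,F)$. The curve $X'$ has genus $4a^2 - 1 - 2b = 2g-5$, and $x$ and $y$ have degree at most $2a+2$ on it. The involution $\s$ acts freely on $X'$.

Glue, equivariantly, the two points where $x = 0$ to the two points where $x = \infty$, and do the same for $y$. We obtain an irreducible curve $X_0$ with four nodes. It is an \'etale double cover of a stable curve $C_0$ of genus $g$ with two nodes. Let $(T,0)$ be the base of an algebraic versal deformation of $C_0$. After an \'etale base change, the cover extends to a family ${\cal X} \ra T$ which has a section through its smooth locus.

\medskip

\noindent {\bf Proposition 4.} {\it Fix $r \leq 576$ and positive integers $n_1, \ldots, n_r$. Every smooth fiber $X$ close enough to $X_0$ has the following property. Let $p_1, \ldots, p_r$ be maps $\G \ra X$, and let $W$ be the sum of their graphs with multiplicities $n_i$. If $W \ne \s W$, any subscheme of $\G$ over which $W$ and $\s W$ coincide has length at most $(2a+11) \, e(W)$.}

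\medskip

\noindent {\bf 2.4. Proof of Proposition 4.} Let ${\cal Y}$ be the $r$-th fiber power of ${\cal X}$ over $T$. Let ${\cal Z} \subset {\cal X} \times_T {\cal Y}$ be defined by the product of the ideals of the $2r$ sections $p_i$ and $\s p_i$. It is finite over ${\cal Y}$. The formula
$$
\Lb(\varphi) = \sum_i n_i \, (\varphi(p_i) - \varphi(\s p_i)) \leqno (4)
$$
defines an $\Oc_{\cal Y}$-linear map from the direct image of $\Oc_{\cal Z}$ onto an ideal ${\cal I} \subset \Oc_{\cal Y}$. Let ${\cal Y}'$ be the blow-up of ${\cal I}$, and ${\cal M}$ the line bundle ${\cal I} \, \Oc_{{\cal Y}'}$. Let $\xi$ be the sum, with weights $n_i$, of the pull-backs to ${\cal Y}'$ of the section of ${\cal X}$.

We shall prove that ${\cal M} + (2a+10) \xi$ is nef on the fiber ${\cal Y}'_0$. Since ${\cal M} + k \xi$ is ample there for large $k$, the class ${\cal M} + (2a+11) \xi$ will be ample on ${\cal Y}'_0$, hence on nearby fibers ([L2], Th.~1.2.17). This is enough. Indeed a curve $\G$ as in the statement lifts to ${\cal Y}'$, the bundle ${\cal M}$ pulls back to ${\cal I} \, \Oc_{\G}$, and $\Lb$, being the difference of the traces over $W$ and $\s W$, vanishes on the given subscheme.

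\smallskip

So consider a map $\G \ra {\cal Y}'_0$. It defines maps $p_i : \G \ra X_0$. Let $e = \sum n_i \deg p_i$ and let $M$ be the pull-back of ${\cal M}$. We want
$$
\deg M \geq -(2a+10) \, e \, . \leqno (5)
$$
By base change, $\Lb$ becomes a surjection onto $M$. It is defined on the functions on $X_0 \times \G$ modulo the product of the ideals of the $2r$ graphs. Over the generic point of $\G$ it is a sum of components $\Lb_q$, indexed by the distinct maps $q$ among the $p_i$ and $\s p_i$. Call {\it support} the set of those $q$ with $\Lb_q \ne 0$. It is not empty, and it is $\s$-stable because $\Lb(\varphi \circ \s) = -\Lb(\varphi)$.

\smallskip

{\it Assume that the support contains a constant map}, with value $w$. Let $k$ be the largest integer such that $\Lb_w$ does not kill $I_w^k$. Pick $\varphi \in I_w^k \subset \Oc_{X_0,w}$ such that the rational section $\theta = \Lb_w(\varphi)$ of $M$ is not zero. This section depends only on $\varphi$ modulo $I_w^{k+1}$.

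Given $s \in \G$, we may take $\varphi$ regular at all the points $p_i(s)$ and $\s p_i(s)$, and vanishing to order $2r$ at the values of the other constant maps. For each non-constant $q$ in our list of $2r$ maps, choose a function $u_q$, regular at these points, such that $u_q(w) - u_q \circ q$ generates $I_w \, \Oc_{\G,s}$ (the pull-back by $q$). Then
$$
\Lb \Bigl( \varphi \prod_q (u_q - u_q \circ q) \Bigr) = \theta \prod_q (u_q(w) - u_q \circ q) \, ,
$$
and the left hand side is regular at $s$. The scheme $q^{-1}(w)$ has length at most $2 \deg q$. So $\theta$ has at most $4e$ poles, and (5) holds.

\smallskip

{\it Assume now that the support contains no constant map.} We lift the non-constant maps to $X'$, and in what follows sums and products are taken over these maps only. Then $\Lb$ can be applied to a holomorphic function $\varphi$ on $X' \times \G$, defined near their values at $s$.

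Let $\kappa$ be a $\s$-invariant local equation of $\partial$ on $X'$. Multiples of $\kappa$ descend to $X_0$, while $\Lb$ kills $\varphi \prod_i (\kappa \circ p_i - \kappa)$. Expanding the product, we see that $\Lb(\varphi) \prod_i \kappa \circ p_i$ is a regular section of $M$. In other words $\Lb(\varphi)$ is a section of
$$
M' = M \Bigl( \sum_i p_i^* \partial \Bigr) \, , \qquad \deg M' \leq \deg M + 8e \, .
$$
It remains to check that $\deg M' \geq -(2a+2) \, e$.

Apply Proposition~3 to the support, to get $q_0$ and $f$. For a general $v \in \Cb$, put
$$
\psi = (v-f)/(v+f) \, ,
$$
so that $\psi \circ \s = 1/\psi$. Choose $s_0 \in \G$ with $f(q_0(s_0)) = v$. No other member $q$ of the support satisfies $f(q(s_0)) = v$. Let $W$ be the weighted sum of the graphs of the $p_i$. There are two cases.

\smallskip

If $W \ne \s W$, then $M = {\cal I} \, \Oc_{\G}$ and $\Lb$ is given by (4). Its values on functions on $X' \times \G$ form an ideal ${\cal I}' \subset M'$. The rational function
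$$
G = \prod_i (\psi \circ p_i)^{n_i}
$$
has at most $(2a+2) \, e$ poles. It is not constant, since it has a zero or a pole at $s_0$. Near a zero of ${\cal I}'$ we can choose a branch of $\log \psi$ which is odd under $\s$, and then $G = \exp (\Lb(\log \psi)/2)$. Thus $G-1$ lies in ${\cal I}'$ at such a point. So ${\cal I}'$ has colength at most $(2a+2) \, e$, as required.

\smallskip

If $W = \s W$, let $w_q$ be the multiplicity of $q$ in $W$. At a general point of $\G$, the component $\Lb_q$ is a differential operator of order at most $w_q$, without constant term. To see this, work on ${\cal Y}$, with a fiber coordinate centered at one of the sections which specialize to $q$. The value of $\Lb_q$ on the $k$-th power of this coordinate is the difference of the $k$-th power sums of two lists of $w_q$ functions, all of which vanish on $\G$. It is zero if $k = 0$. If $k > w_q$, Newton's identities write it as a combination of the first $w_q$ differences with coefficients vanishing on $\G$, so its image in $M$ is zero.

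It follows that $\Lb(\log \psi)$ does not depend on the branches, and defines a meromorphic section of $M'$. Its poles occur where $f \circ q = v$ for some $q$. As $v$ is general, their total order is at most
$$
\sum_q w_q \deg (f \circ q) \leq (2a+2) \, e \, .
$$
At $s_0$ its polar part is that of $2 \Lb_{q_0} (\log (v-f))$, which is not zero. So the section is not zero, and (5) is proved. \hfill q.e.d.

\bigskip

\noindent {\bf 2.5.} We now place some of these fibers on abelian surfaces.

\medskip

\noindent {\bf Proposition 5.} {\it There are smooth fibers $X$, arbitrarily close to $X_0$, which satisfy {\rm (H)} with $N = 4a(a+1)$, and on which $\s$ is induced by a translation of $S$.}

\medskip

\noindent {\bf 2.6. Proof of Proposition 5.} Let $C' = X'/\s$, and let $\Delta \subset C'$ be the four points above the nodes of $C_0$. The forms $\omega_1 = dx/x$ and $\omega_2 = dy/y$ descend to sections of $K_{C'}(\Delta)$. They have no common zero, since the curve $F = 0$ is immersed. The form $\omega_1$ has residues $\pm a$ at the first node, $\omega_2$ has residues $\pm (a+1)$ at the second, and they have no other poles.

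Put $\eta_1 = (2\pi i,0)$ and $\eta_2 = (0,2\pi i)$. The periods of $(\omega_1,\omega_2)$ on $C' - \Delta$ lie in the group
$$
\Pi_0 = \Zb \eta_1 + \Zb \eta_2 + \Zb (\eta_1 + \eta_2)/2 \, .
$$
A loop lifts to $X'$ exactly when its period lies in $\Zb \eta_1 + \Zb \eta_2$.

\smallskip

Let $t_1,t_2$ be the parameters on $T$ which smooth the nodes. On nearby curves choose a symplectic basis $(A_l,B_l)$, where $A_1,A_2$ are the vanishing cycles and the cycles of index $l \geq 3$ come from $C' - \Delta$. Extend $\omega_1$ and $\omega_2$ to these curves by keeping their $A$-periods fixed. Let $\Sigma \subset T$ be the analytic germ on which their periods along $B_3, \ldots, B_g$ also stay fixed.

On the locus $t_1 = t_2 = 0$, Rauch's variational formula identifies the differentials of these $2(g-2)$ equations, up to a constant, with the quadratic differentials $\omega_i u_l$. Here $(u_l)$ is the normalized basis of $H^0(C',K_{C'})$. These are linearly independent: if $\omega_1 u + \omega_2 u' = 0$, then $u/\omega_2$ is a section of $\Oc_{C'}(-\Delta)$, hence zero. Therefore $\Sigma$ is smooth and $(t_1,t_2)$ is a submersion on it.

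\smallskip

The period vectors along $B_1$ and $B_2$ are, up to signs,
$$
\beta_1 = (a \log t_1 + h_{11} , \, h_{12}) \, , \qquad \beta_2 = (h_{21} , \, (a+1) \log t_2 + h_{22}) \, ,
$$
with $h_{ij}$ holomorphic ([F], Ch.~III). So, for a smooth curve $C$ in $\Sigma$ close to $C_0$, the group $\Pi = \Pi_0 + \Zb \beta_1 + \Zb \beta_2$ is a lattice in $\Cb^2$, and it contains all the periods. We get a map from $C$ to $S' = \Cb^2 / \Pi$. This torus is a quotient of the Jacobian of $C$, hence an abelian surface. The class of $C$ in $H_2(S',\Zb) = \wedge^2 \Pi$ is
$$
\pm a \, \eta_1 \wedge \beta_1 \pm (a+1) \, \eta_2 \wedge \beta_2 \quad \hbox{modulo} \ \wedge^2 \Pi_0 \, .
$$
It is primitive, so $C$ maps birationally onto its image. Its square is $4a(a+1) = N$.

\smallskip

On $t_1 = t_2 = 0$ we have $\exp (2 h_{12}) = \lambda^{\pm(a+1)}$ for the curves of \S~2.3, and these curves stay in $\Sigma$ when $(\lambda,F)$ varies. Consequently the two entries of $\beta_1$ and the second entry of $\beta_2$ are independent functions on $\Sigma$. The polarized surfaces $S'$ thus fill an open set of their moduli space. We may choose $C$, arbitrarily close to $C_0$, so that its class generates the N\'eron--Severi group of $S'$.

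The character of $H_1(C,\Zb)$ defining $X$ factors through $\Pi$. So $X$ is the pull-back of $C$ by an isogeny $\pi : S \ra S'$ of degree two. Its image $H = \pi^* C$ satisfies $H^2 = 2N$ and $D \cdot H = \pi_* D \cdot C \in N\Zb$. Finally $h = 2g-1$, and (3) gives $\nu \leq N/200$. \hfill q.e.d.

\vglue 1cm

\noindent {\bf 3. Degrees and multiplicities in Prym varieties}

\smallskip

\noindent {\bf 3.1.} Recall that $P$ is the image of $1-\s$ in the Jacobian $J$ of $X$, and that $\Theta$ restricts to $2\Xi$ on $P$. Choose $X$ as in Proposition~5, so close to $X_0$ that Proposition~4 applies to the finitely many systems of weights with $r \leq 576$ and $\sum n_i \leq N/100$.

\medskip

\noindent {\bf Proposition 6.} {\it The Prym variety of this cover has the following properties.

\noindent {\rm i)} Every non-constant map $\gamma : \G \ra P$ satisfies $\deg \gamma^* \Xi \geq (\sqrt{2g} - 21) \, m(\gamma)$.

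\noindent {\rm ii)} For $1 \leq k \leq g-1$ there is a closed subset $V_k \subset P$, of dimension less than $k$, such that $\deg \gamma^* \Xi \geq \sqrt{2gk} \, m(\gamma) / 400$ whenever $\gamma(\G) \not\subset V_k$.}

\medskip

\noindent {\bf 3.2. Proof of Proposition 6.} Write $m = m(\gamma)$ and $d = \deg \gamma^* \Xi$. Both inequalities hold if $d \geq Nm/400$, so we assume the contrary. In particular $m > 0$.

By Proposition~1 ii), for almost all $s$ we have $\gamma(s) = \iota^* \alpha \ot \Oc_X(D-D')$, where we can take $D$ and $D'$ disjoint. The involution $\s$ inverts $\gamma(s)$, and it fixes $\alpha$ because it is a translation. Therefore
$$
\Oc_X(D' + \s D' - D - \s D) \simeq \iota^* \alpha^{\ot 2} \, .
$$
By Proposition~1 i), $\alpha^{\ot 2}$ is trivial and $D' + \s D' = D + \s D$, whence $D' = \s D$.

There are finitely many choices for $\alpha$ and $\deg D$. After replacing $\G$ by a finite cover, we may thus assume that $\alpha$ is constant and that $D$ is the fiber of a sum $W$ of $j \leq N/100$ graphs. At a point where $\gamma$ vanishes, Proposition~1 i) shows that $\alpha$ is trivial. Removing conjugate pairs of graphs, we arrive at
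$$
\gamma = \sum_{i=1}^r n_i \, (p_i - \s p_i) \, , \qquad n_i > 0 \, , \qquad j = \sum n_i \leq N/100 \, , \leqno (6)
$$
where the $2r$ maps $p_i$ and $\s p_i$ are distinct. Put $e = e(W)$.

\smallskip

By Proposition~1 i), $X$ has no pencil of degree $j$. Its $j$-th symmetric power therefore embeds in $\Pic^j(X)$. So $W$ and $\s W$ coincide over the scheme $\gamma^{-1}(0)$, and $W \cdot \s W \geq jm$. Using Proposition~2 we get
$$
d = -{1 \over 4} (W - \s W)^2 = (2g-2) \, e - \delta(W) + {W \cdot \s W \over 2} \geq (2g - 2 - 4\sqrt{jN}) \, e + {jm \over 2} \, . \leqno (7)
$$
By (3), the last coefficient of $e$ is at least $N/2$.

\smallskip

Let $q_1, \ldots, q_{2r}$ be our maps and $Q_1, \ldots, Q_{2r}$ their graphs. Given $s \in \G$, choose a function $u$ which separates the distinct points $q_l(s)$ and is a local coordinate at each of them. The functional (4) vanishes on $\gamma^{-1}(0)$. Its value on $\prod_{l \ne i} (u - u \circ q_l)$ is a non-zero constant times $\prod_{l \ne i} (u \circ q_i - u \circ q_l)$. Hence, for every $i$,
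$$
m \leq \sum_{l \ne i} Q_i \cdot Q_l \, .
$$
Sum over $i$ and apply Proposition~2 to $\sum Q_l$. This gives $2rm \leq 16 \sqrt{2rN} \, e$, so that $m \leq 12 \sqrt{N/r} \, e$. By (7),
$$
d \geq \sqrt{Nr} \, m / 24 \, . \leqno (8)
$$
This proves ii), with $V_k$ the union of the images of the finitely many maps $X^r \ra J$ given by (6) with $r < k$, intersected with $P$. It also proves i) when $r \geq 576$.

\smallskip

When $r < 576$, Proposition~4 gives $m \leq (2a+11) \, e$. Since $\sqrt N \leq 2a+11 \leq \sqrt{2g} + 13$, we deduce from (7) that
$$
{d \over m} \geq {2g-2 \over \sqrt{2g} + 13} - 4 \sqrt j + {j \over 2} \geq \sqrt{2g} - 13 - 8 \, .
$$
\hfill q.e.d.

\bigskip

\noindent {\bf 3.3.} For any Prym variety and $1 \leq k \leq g-1$, define (compare [D], \S~6)
$$
\ve_k(P) = \inf_Z \left( {\Xi^k \cdot Z \over \mult_0 Z} \right)^{1/k} \, ,
$$
where $Z$ runs over the $k$-dimensional subvarieties of $P$ through the origin. Thus $\ve_1(P) = \ve(P)$.

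The moduli space of \'etale double covers of curves of genus $g$ is irreducible. A cover is called {\it very general} when it lies outside a suitable countable union of proper closed subsets. Any subvariety of a very general Prym variety spreads out over a variety dominating the moduli space. It specializes, in every other Prym variety, to an effective cycle with the same degree and at least the same multiplicity at $0$. So each $\ve_k$ takes its largest value on the very general cover.

\medskip

\noindent {\bf Theorem 1.} {\it For $g$ large enough, the Prym variety of a very general \'etale double cover of a curve of genus $g$ satisfies}
$$
\sqrt{2g} - 21 \leq \ve(P) \leq \sqrt{2g-4} \, .
$$

\noindent {\bf Proof of Theorem 1.} The lower bound follows from Proposition~6 i). The upper bound is Bauer's theorem [Ba]. \hfill q.e.d.

\medskip

\noindent {\bf Theorem 2.} {\it Under the same hypotheses, for every $k$ with $1 \leq k \leq g-1$,}
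$$
\sqrt{gk} / 500 \leq \ve_k(P) \leq 4 \sqrt{gk} \, .
$$

\noindent {\bf 3.4. Proof of Theorem 2.} Let $Z \subset P$ be a subvariety of dimension $k \geq 2$ through $0$. Let $\pi : Z' \ra Z$ be a resolution on which the inverse image of the origin is a divisor $E$. Then $\mult_0 Z = -(-E)^k$.

Suppose that $\pi^* \Xi - tE$ is equivalent to an effective $\Qb$-divisor $D$. Write $D = D_1 + D_2$, where $D_2$ collects the components contained in $E$. Since $-E$ is nef on these components,
$$
\mult_0 (\pi_* D) = - D_1 \cdot (-E)^{k-1} \geq - D \cdot (-E)^{k-1} = t \, \mult_0 Z \, .
$$
As $\Xi^k \cdot Z = \Xi^{k-1} \cdot \pi_* D$, we obtain
$$
\Xi^k \cdot Z \geq t \, \ve_{k-1}(P)^{k-1} \, \mult_0 Z \, . \leqno (9)
$$

Take first the cover of \S~3.1, and put $t_k = \sqrt{2gk}/400$. By Proposition~6 ii), $\pi^* \Xi - t_k E$ is non-negative on every curve which meets a certain dense open subset of $Z'$. A class which is non-negative on all covering families of curves is pseudo-effective ([BDPP], Th.~0.2). So $\pi^* \Xi - tE$ is big for rational $0 < t < t_k$, and (9) applies. By induction,
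$$
\ve_k(P) \geq (t_1 \cdots t_k)^{1/k} \geq \sqrt{2gk/3} \, / 400 \geq \sqrt{gk}/500 \, .
$$
By \S~3.3, the same holds for the very general cover.

\smallskip

We turn to the upper bound. Counting sections shows that $\pi^* \Xi - tE$ is big whenever $t > 0$ and $t^k \, \mult_0 Z < \Xi^k \cdot Z$. So (9) gives $\ve_{k-1} \leq \ve_k$. In particular $\ve_k \leq \ve_{g-1} \leq g$, which suffices when $k \geq g/16$. For the other values of $k$, it is enough to prove that $\ve_k \leq \sqrt{8gk}$ when $k = 2i$ is even and less than $g/4$.

By Proposition~1 i) and semi-continuity, the very general $X$ has no pencil of degree $k$. Consider the map
$$
\phi : X^{(k)} \ra P \, , \qquad D \mapsto D - \s D \, ,
$$
on the symmetric power. Its fiber over $0$ is the fixed scheme of $\s$, namely $C^{(i)}$. The conormal bundle of this fiber is the tautological bundle attached to $K_C \ot \eta$, where $\eta$ is the point of order two defining the cover. Its top Segre number is the one which computes the degree of the $i$-th secant variety of the Prym-canonical curve. It equals
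$$
\sum_{l=0}^{i} {g-1-i-l \choose i-l} {g \choose l} \geq {g \choose i} \geq (2g/k)^{k/2} \leqno (10)
$$
([S], Prop.~1 and \S~1.2; the computation rests on [ACGH], p.~340, and depends only on the degree of the line bundle). Since this number is positive, $\phi$ is generically finite, and the sum in (10) is the multiplicity at $0$ of the cycle $\phi_* X^{(k)}$.

On the other hand, $(1-\s)^* \Theta + (1+\s)^* \Theta$ is numerically equivalent to $4\Theta$. If $\theta$ is the pull-back of $\Theta$ to $X^{(k)}$, it follows that $2\theta - \phi^* \Xi$ is nef. By Poincar\'e's formula,
$$
(\phi^* \Xi)^k \leq 2^k \theta^k \leq (4g)^k \, .
$$
Together with (10), this gives $\ve_k(P) \leq \sqrt{8gk}$. \hfill q.e.d.

\vglue 2cm

\centerline{\bf References}

\medskip

\item{[AB]} D. Arcara, A. Bertram : Bridgeland-stable moduli spaces for $K$-trivial surfaces, {\it J. Eur. Math. Soc.} {\bf 15}, 2013, 1-38.

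\item{[ACGH]} E. Arbarello, M. Cornalba, P.A. Griffiths, J. Harris : Geometry of Algebraic Curves, Vol.~I, Springer-Verlag, 1985.

\item{[Ba]} T. Bauer : Seshadri constants and periods of polarized abelian varieties, {\it Math. Ann.} {\bf 312}, 1998, 607-623.

\item{[BM]} A. Bayer, E. Macr\`\i\ : Projectivity and birational geometry of Bridgeland moduli spaces, {\it J. Am. Math. Soc.} {\bf 27}, 2014, 707-752.

\item{[Be]} A. Beauville : Prym varieties and the Schottky problem, {\it Invent. Math.} {\bf 41}, 1977, 149-196.

\item{[BDPP]} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell : The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, {\it J. Algebraic Geom.} {\bf 22}, 2013, 201-248.

\item{[BS]} P. Buser, P. Sarnak : On the period matrix of a Riemann surface of large genus, {\it Invent. Math.} {\bf 117}, 1994, 27-56.

\item{[CK]} C. Ciliberto, A. Kouvidakis : On the symmetric product of a curve with general moduli, {\it Geom. Dedicata} {\bf 78}, 1999, 327-343.

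\item{[D]} J.-P. Demailly : Singular hermitian metrics on positive line bundles, {\it Lecture Notes in Math.} {\bf 1507}, 1992, 87-104.

\item{[F]} J. Fay : Theta functions on Riemann surfaces, {\it Lecture Notes in Math.} {\bf 352}, 1973.

\item{[K]} A. Kouvidakis : Divisors on symmetric products of curves, {\it Trans. Am. Math. Soc.} {\bf 337}, 1993, 117-128.

\item{[L1]} R. Lazarsfeld : Lengths of periods and Seshadri constants of abelian varieties, {\it Math. Res. Lett.} {\bf 3}, 1996, 439-447.

\item{[L2]} R. Lazarsfeld : Positivity in Algebraic Geometry I, Springer-Verlag, 2004.

\item{[Re]} I. Reider : Vector bundles of rank $2$ and linear systems on algebraic surfaces, {\it Annals of Math.} {\bf 127}, 1988, 309-316.

\item{[Ro]} J. Ross : Seshadri constants on symmetric products of curves, {\it Math. Res. Lett.} {\bf 14}, 2007, 63-75.

\item{[S]} C. Soul\'e : Secant varieties and successive minima, {\it J. Algebraic Geom.} {\bf 13}, 2004, 323-341.

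\bye
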